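\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\Prob}{\mathsf{Prob}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calS}{\mathcal{S}}

\title{On How Close Cyclic Codes Come to Being Asymptotically Good}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Motivated by the question of whether cyclic codes are asymptotically
good, four relaxations of that question are answered in the affirmative.
Over every field $\GF(q)$, explicit cyclic codes of length~$n$ are
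constructed with relative distance arbitrarily close to $1-1/q$ and
dimension $n/(\log n)^{O(\log\log\log n)}$.
Asymptotically good cyclic codes, of any rate below~$1$, are shown to
exist over fields of size at most $\exp((\log n)^\varepsilon)$.
Over fields of size $\exp((\log\log n)^{O(1)})$, any such rate is
attained with distance $n/\exp((\log\log n)^{1/2+o(1)})$.
Finally, over every finite field, asymptotically good shortened cyclic
codes are constructed in polynomial time, with shortening by a factor of
only $O(\log^2 n)$. The original question remains open.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Write $\F=\GF(q)$. A polynomial $g(x)\in\F[x]$ of degree $n-k$ generates
a linear code of length~$n$ and dimension~$k$, which consists of the
multiples of $g(x)$ of degree less than~$n$. The code is \emph{cyclic}
if $g(x)$ divides $x^n-1$. If $g(x)$ divides $x^N-1$ for some $N\ge n$,
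it is a \emph{shortened cyclic code}, obtained from a cyclic code of
length~$N$. The \emph{rate} of the code is $k/n$, and its
\emph{relative distance} is its minimum Hamming distance divided by~$n$.
A sequence of codes with $n\to\infty$ is \emph{asymptotically good} if
both quantities are bounded away from zero.

This paper is concerned with the following two problems.

\begin{problem}[Cyclic codes]
\label{prob:cyclic}
Decide whether there are asymptotically good cyclic codes over a fixed
field. Failing that, determine how little one has to concede in the
rate, in the distance, or in the field size.
\end{problem}

\begin{problem}[Shortened cyclic codes]
\label{prob:shortened}
Construct asymptotically good shortened cyclic codes efficiently, with
as little shortening as possible.
\end{problem}

We do not settle the first part of Problem~\ref{prob:cyclic}. We show,
however, that a small concession suffices. In Section~\ref{sec:fixed} we
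obtain, over any fixed field, constant relative distance at rate
\begin{equation}
\label{eq:rate}
(\log n)^{-O(\log\log\log n)} ,
\end{equation}
and in Section~\ref{sec:good} we obtain constant relative distance and
constant rate over fields of size
\begin{equation}
\label{eq:field}
q\le\exp\bigl((\log n)^\varepsilon\bigr) ,
\end{equation}
for any $\varepsilon>0$. Section~\ref{sec:beyond} treats much smaller
fields, and Section~\ref{sec:shortened} addresses
Problem~\ref{prob:shortened}.

Both problems are tied to the number of divisors of a polynomial.
Kasami~\cite{Kasami} and Piret~\cite{Piret} proved by averaging that
shortened cyclic codes approach the Gilbert--Varshamov bound. Piret's
proof bounds the number of divisors of a polynomial of degree~$n$, and
Berman and Roth~\cite{BR} showed that the maximum of this number is
$2^{(1+o(1))n/\log_q n}$. These averaging arguments give no efficient
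construction, and they allow $N$ to be exponential in~$n$. Nor do they
carry over to cyclic codes: by the same estimate, applied to $x^n-1$,
there are only $2^{o(n)}$ cyclic codes of length~$n$, against
exponentially many light words that have to be avoided.

Problem~\ref{prob:cyclic} dates from the 1960s (see~\cite{EKL,MW}).
Several classes of cyclic codes are known to be bad, among them
primitive BCH codes~\cite{LW}, codes with an affine-invariant
extension~\cite{Kasami}, codes whose lengths are composed of a fixed
finite set of primes~\cite{Berman}, and locally testable cyclic
codes~\cite{BSS}. On the positive side, primitive BCH codes of constant
rate have relative distance of order $1/\log_q n$
(see~\cite{Berlekamp} for the binary case), so they are good when
$q\ge n^{\Omega(1)}$. Over a fixed field, BCH codes of designed distance
$\delta n$ have dimension $n^{1-c}$, with $c>0$ depending on~$\delta$
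\cite{Mann}. Berlekamp and Justesen~\cite{BJ} concatenated
quadratic-residue codes with Reed--Solomon codes and reached relative
distance of order $1/\sqrt{\log n}$ at rates below $1/2$, assuming a
form of Artin's conjecture. Evra, Kowalski, and Lubotzky~\cite{EKL}
derived good cyclic codes from an unproved uncertainty principle.
As far as we know, linear distance had been attained only at a
polynomially small rate or over a polynomially large field; this should
be compared with~(\ref{eq:rate}) and~(\ref{eq:field}). We are also not
aware of an earlier polynomial-time solution to
Problem~\ref{prob:shortened}.

Precise statements follow in Section~\ref{sec:results}. We write
$[i:j]$ for the set of integers from~$i$ to~$j$, and logarithms are
natural unless a base is shown.

\section{Summary of results}
\label{sec:results}

\emph{Linear distance over a fixed field.}
The first result, proved in Section~\ref{sec:fixed}, covers every
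relative distance below the Plotkin limit.

\begin{theorem}
\label{thm:fixed}
Fix a prime power~$q$ and $\delta\in(0,1-1/q)$. For infinitely many~$n$
there is an explicit cyclic code of length~$n$ over $\GF(q)$ with
relative distance at least~$\delta$ and rate at least
\[
(\log n)^{-(1+o(1))\log_2\log\log n} .
\]
\end{theorem}

\emph{Good codes over small fields.}
In Section~\ref{sec:good} we keep both the rate and the relative
distance constant, and let the field grow more slowly than any power
of the length.

\begin{theorem}
\label{thm:good}
For every $R\in(0,1)$ and $\varepsilon>0$ there is $\delta>0$ with the
following property. For infinitely many~$n$ there are a prime
$q\le\exp((\log n)^\varepsilon)$ and a cyclic code of length~$n$ over
$\GF(q)$ with rate at least~$R$ and relative distance at least~$\delta$.
\end{theorem}

\emph{Beyond the product bound.}
Theorem~\ref{thm:good} uses a product of $t$ short cyclic codes, and its
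distance guarantee decays at least exponentially in~$t$. In
Section~\ref{sec:beyond} we replace the product by a tree of randomly
chosen constituents, which reduces the loss to $t^{-O(\sqrt t)}$. This
gives the next theorem.

\begin{theorem}
\label{thm:beyond}
Fix $R\in(0,1)$. For infinitely many~$n$ there are a prime
$q\le\exp((\log\log n)^{32})$ and a cyclic code of length~$n$ over
$\GF(q)$ with rate at least~$R$ and relative distance at least
\[
\exp\Bigl(-O\bigl(\sqrt{\log\log n\cdot\log\log\log n}\,\bigr)\Bigr) .
\]
\end{theorem}

This relative distance is $(\log n)^{-o(1)}$. Over fields of the same
size, the BCH bound gives $(\log n)^{-1+o(1)}$, and the square-root
bound used in~\cite{BJ} gives at best $(\log n)^{-1/2+o(1)}$.

\emph{Shortened cyclic codes.}
The last result, proved in Section~\ref{sec:shortened}, is a
constructive counterpart of the theorems of Kasami and Piret. It does
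not reach the Gilbert--Varshamov bound.

\begin{theorem}
\label{thm:shortened}
For every prime power~$q$ and $R\in(0,1)$ there is $\delta>0$ with the
following property. For infinitely many~$n$ one can compute, in
deterministic time $n^{O(1)}$, a polynomial $g(x)$ over $\GF(q)$ which
generates a code of length~$n$, rate at least~$R$, and relative distance
at least~$\delta$, and which divides $x^N-1$ for some~$N$ with
$n\le N=O(n\log^2 n)$.
\end{theorem}

\section{Lifting a spectrum}
\label{sec:lifting}

This section contains the two lemmas on which
Theorems~\ref{thm:fixed}--\ref{thm:beyond} rely.

Let $n$ be coprime to~$q$, and let $U_n$ be the group of $n$th roots of
unity in the algebraic closure~$\Fbar$. The monomials $x^e$, for
$e\in\Z_n$, form a basis of the functions $U_n\to\Fbar$. For a nonempty
$S\subseteq\Z_n$, let $V_n(S)$ be the $\Fbar$-span of
$\{x^e:e\in S\}$. The \emph{relative weight} of a function is the
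fraction of points at which it is nonzero, and $\delta_n(S)$ denotes the
least relative weight of a nonzero function in $V_n(S)$. We record two
facts.
\begin{itemize}
\item[(F1)]
$\delta_n(S)$ is unchanged if $S$ is translated or is multiplied by a
unit of~$\Z_n$.
\item[(F2)]
If $S$ is contained in $\ell$ consecutive residues, then
$\delta_n(S)\ge1-(\ell-1)/n$, as is seen by counting the roots of a
polynomial.
\end{itemize}

Call $S$ \emph{closed} if $qS=S$. The word \emph{orbit} will always
refer to multiplication by~$q$. When $S$ is closed, the $\F$-valued
functions in $V_n(S)$ form a cyclic code of length~$n$ and
dimension~$|S|$ \cite[Ch.~8]{MS}, whose relative distance is at least
$\delta_n(S)$. Our task is therefore to find large closed sets~$S$ for
which $\delta_n(S)$ is large.

The next lemma expresses the concatenated structure of cyclic
codes~\cite{BJ,Jensen}.

\begin{lemma}
\label{lem:concatenation}
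Let $n=ab$, let $S'\subseteq\Z_n$ be nonempty, and let $S$ be the image
of $S'$ in~$\Z_a$. Represent each element of~$S$ by an integer~$u$, and
put $J_u=\{v\in\Z_b:u+av\in S'\}$. Then
\[
\delta_n(S')\ge\delta_a(S)\cdot\min_{u\in S}\delta_b(J_u) .
\]
\end{lemma}

\begin{proof}
A nonzero $f\in V_n(S')$ has the form $f(x)=\sum_u x^u g_u(x^a)$, where
$g_u\in V_b(J_u)$ and some $g_{u_0}$ is nonzero. The map $x\mapsto x^a$
sends $U_n$ onto~$U_b$, and its fibers are the cosets $x_0U_a$. For at
least a fraction $\delta_b(J_{u_0})$ of these cosets we have
$g_{u_0}(x_0^a)\ne0$. On each of them, $z\mapsto f(x_0z)$ is a nonzero
element of $V_a(S)$.
\end{proof}

Part~(a) of the following lemma is the construction of Berlekamp and
Justesen~\cite{BJ}. Part~(b) uses instead, as outer codes, the classical
MDS codes of length $q^m+1$ over $\GF(q^m)$ \cite[Ch.~11]{MS}. Its
conclusion has the same form as its hypothesis, with $m$ doubled, so it
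can be iterated.

\begin{lemma}
\label{lem:lifting}
Let $a$ divide $q^m-1$, let $S\subseteq\Z_a$ be a nonempty closed set
whose orbits all have size~$m$, and let $\eta\in(0,1)$.
\begin{itemize}
\item[(a)]
For $n=q^m-1$ there is a closed set $S'\subseteq\Z_n$ with
\[
\frac{|S'|}{n}\ge(1-\eta)\frac{|S|}{a}
\qquad\text{and}\qquad
\delta_n(S')\ge\eta\,\delta_a(S) .
\]
\item[(b)]
Suppose that $a=q^m-1$ and $\eta q^m\ge4$. For $n=q^{2m}-1$ there is a
closed set $S'\subseteq\Z_n$, whose orbits all have size~$2m$, with
\[
\frac{|S'|}{n}\ge\frac{\eta}{2}\cdot\frac{|S|}{a}
\qquad\text{and}\qquad
\delta_n(S')\ge(1-\eta)\,\delta_a(S) .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $Q=q^m$ and $b=n/a$. Choose one integer~$u$ to represent each orbit
in~$S$. For each of them we will select $J_u\subseteq\Z_b$ so that
$X_u=\{u+av:v\in J_u\}\subseteq\Z_n$ satisfies $QX_u=X_u$. The set
\[
S'=\bigcup_u\,\bigcup_{i=0}^{m-1}q^iX_u
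\]
is then closed. The sets $q^iX_u$ lie above distinct elements of~$S$,
and they account for all of its elements. With the representative
$q^iu$, the fiber in Lemma~\ref{lem:concatenation} is $q^iJ_u$. Hence,
by~(F1),
\begin{equation}
\label{eq:lifting}
\frac{|S'|}{n}\ge\frac{|S|}{a}\cdot\min_u\frac{|J_u|}{b}
\qquad\text{and}\qquad
\delta_n(S')\ge\delta_a(S)\cdot\min_u\delta_b(J_u) .
\end{equation}

\emph{(a)}
Here $Q\equiv1\pmod n$, so any choice of $J_u$ is admissible. Take
$\lceil(1-\eta)b\rceil$ consecutive residues and apply~(F2)
and~(\ref{eq:lifting}).

\emph{(b)}
Here $a=Q-1$ and $b=Q+1$, so
\[
Q(u+av)=u+a(u+Qv)\equiv u+a(u-v)\pmod n .
\]
Thus multiplication by~$Q$ acts on~$v$ as the reflection $v\mapsto u-v$.
Put $\ell=\lceil\eta b\rceil\le b$, and let $J_u$ be the image in~$\Z_b$
of
\[
\{v\in\Z:0<|2v-u|<\ell\} .
\]
This set of integers is invariant under the reflection, lies within
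$\ell$ consecutive integers, and has at least $\ell-2\ge\eta b/2$
elements. Both inequalities now follow from~(F2) and~(\ref{eq:lifting}).
Moreover, $2v\not\equiv u\pmod b$ for $v\in J_u$, so $Q$ fixes no
element of~$X_u$. The size of an orbit in~$S'$ is a multiple of~$m$ and
a divisor of~$2m$, and therefore it equals~$2m$.
\end{proof}

\section{Linear distance over a fixed field}
\label{sec:fixed}

We derive Theorem~\ref{thm:fixed} from a statement with free parameters.

\begin{proposition}
\label{prop:tower}
Let $\eta\in(0,1)$, let $m$ be the least integer with $q^m\ge4/\eta$,
and let $k\ge0$. There is a cyclic code of length $n=q^{2^km}-1$ over
$\GF(q)$ with rate at least $(\eta/(4q))\cdot(\eta/2)^k$ and relative
distance at least $(1-1/q)(1-\eta)^k$.
\end{proposition}

\begin{proof}
Start from $a=q^m-1$ and the single orbit
$S=\{1,q,\ldots,q^{m-1}\}\subseteq\Z_a$. The minimality of~$m$ gives
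$|S|/a\ge q^{-m}>\eta/(4q)$, and (F2) gives
\[
\delta_a(S)\ge1-\frac{q^{m-1}-1}{q^m-1}\ge1-\frac1q .
\]
Now apply Lemma~\ref{lem:lifting}(b) $k$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Write $\delta=(1-1/q)(1-\varepsilon)$, and use
Proposition~\ref{prop:tower} with $\eta=\varepsilon/k$ and $k\to\infty$.
Since $(1-\eta)^k\ge1-\varepsilon$, the relative distance is at
least~$\delta$. The rate is at least $\exp(-k\log k-O(k))$. As
$m=O(\log k)$, we have $k=(1+o(1))\log_2\log n$ and, so,
\[
k\log k=(1+o(1))\cdot\log\log n\cdot\log_2\log\log n .
\]
The construction involves no search, and it lists the closed set in time
polynomial in~$n$.
\end{proof}

\begin{remark}
With $\eta$ fixed, Proposition~\ref{prop:tower} gives, for every
$\varepsilon>0$, cyclic codes over $\GF(q)$ with relative distance at
least $(\log n)^{-\varepsilon}$ and rate $(\log n)^{-O_\varepsilon(1)}$.
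\end{remark}

\section{Good cyclic codes over small fields}
\label{sec:good}

Lemma~\ref{lem:lifting}(a) turns a good closed set with orbits of
size~$K$ into a good cyclic code of length $q^K-1$. To prove
Theorem~\ref{thm:good}, we therefore need good closed sets whose orbits
are very large compared with $\log q$.

We use two published results. Chebotar\"ev's theorem~\cite{SL} states
that if $b$ is prime and $\zeta=e^{2\pi i/b}$, then every square
submatrix of $(\zeta^{jk})_{j,k\in\Z_b}$ is nonsingular. (Its reduction
modulo large primes is discussed in~\cite{EKL,Zhang}.) Linnik's theorem,
with the exponent of Xylouris~\cite{Xylouris}, states that every reduced
residue class modulo~$D$ contains a prime of size $O(D^5)$.

\begin{lemma}
\label{lem:primes}
Let $u$ be a sufficiently large integer and let $1\le t\le\sqrt u$.
There are distinct primes $m_1,\ldots,m_t\in(u,2u]$, distinct primes
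$b_1,\ldots,b_t$ with $m_i^3<b_i\le u^{16}$, and a prime~$q$ with
$\log q=O(u^{16})$, such that the following holds for $\F=\GF(q)$ and
every $i\in[1:t]$.
\begin{itemize}
\item[(a)]
The order of~$q$ modulo~$b_i$ is~$m_i$.
\item[(b)]
A nonzero function $U_{b_i}\to\Fbar$ which is a linear combination of
$h$ monomials has at most $h-1$ zeros.
\end{itemize}
\end{lemma}

\begin{proof}
Put $y=u^{16}$. For each prime $m\in(u,2u]$, Linnik's theorem provides a
prime $b\equiv1\pmod{m^3}$ with $b\le y$. A given~$b$ arises from at
most five values of~$m$, and $(u,2u]$ contains at least $5\sqrt u$
primes. We can therefore select $t$ pairs $(m_i,b_i)$ in which the $m_i$
are distinct and the $b_i$ are distinct.

Consider a minor of the complex Fourier matrix of order~$b_i$. It is a
nonzero algebraic integer of the $b_i$th cyclotomic field, and its
conjugates have absolute value at most~$b_i!$. Its norm is thus a
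nonzero integer with at most $y^3$ prime divisors. Let $P$ be the set of
primes that divide one of these norms, for some~$i$. Then
$|P|\le t\,4^yy^3$. Suppose that $q$ is a prime outside
$P\cup\{b_1,\ldots,b_t\}$. Then all the minors remain nonzero when the
complex root of unity is replaced by a generator of
$U_{b_i}\subseteq\Fbar$, which proves~(b) for such~$q$.

Choose a prime~$\ell$ with $|P|+y<\ell\le2(|P|+y)$. Some nonzero residue
class modulo~$\ell$ contains no element of~$P$. Require that $q$ lie in
this class and also, for each~$i$, in a fixed class of order~$m_i$
modulo~$b_i$. These conditions define a reduced class modulo
$D=\ell\,b_1\cdots b_t$, where $\log D=O(y)$. A second use of Linnik's
theorem yields~$q$.
\end{proof}

In this section and the next, we keep the notation of
Lemma~\ref{lem:primes} and write
\[
A=\prod_{i=1}^t b_i ,\qquad K=\prod_{i=1}^t m_i ,\qquad n=q^K-1 .
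\]
We identify $\Z_A$ with $\prod_i\Z_{b_i}$ and $U_A$ with
$\prod_iU_{b_i}$, so that $x^e$ becomes $\prod_ix_i^{e_i}$. Note that
$A$ divides~$n$, and that the orbit of $e\in\Z_A$ has size~$K$ whenever
all the $e_i$ are nonzero.

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Fix an integer $t>16/\varepsilon$, put $\eta=(1-R)/(2t+1)$, and let
$u\to\infty$. Since $m_i/b_i<u^{-2}$, there is a closed set
$S_i\subseteq\Z_{b_i}\setminus\{0\}$ with
\[
(1-2\eta)b_i\le|S_i|\le(1-\eta)b_i .
\]
Lemma~\ref{lem:primes}(b) gives $\delta_{b_i}(S_i)\ge\eta$. By repeated
use of Lemma~\ref{lem:concatenation} and~(F1), the closed set
$S=\prod_iS_i$ satisfies $\delta_A(S)\ge\eta^t$. Its orbits all have
size~$K$. Hence Lemma~\ref{lem:lifting}(a) produces a cyclic code of
length~$n$ with rate at least $(1-\eta)(1-2\eta)^t\ge R$ and relative
distance at least $\delta=\eta^{t+1}$. Finally, $\log q=O(u^{16})$ and
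$\log n\ge u^t/2$, so $\log q\le(\log n)^\varepsilon$ for large~$u$.
\end{proof}

\section{Beyond the product bound}
\label{sec:beyond}

We now prove Theorem~\ref{thm:beyond}. Let $r$ be a large integer, and
apply Lemma~\ref{lem:primes} with $t=r^2$ and $u=t^2$.

The $t$ coordinates will be split into $r$ blocks. The code imposed on a
block will depend, at random, on the orbits that occur in the earlier
blocks. If a word involves few such orbits, it is heavy for that reason
alone. If it involves many, then its projection to the next block
supports words of many independent codes, and so the projection must be
dense. The idea of varying the constituents of a concatenated code at
random goes back to Thommesen~\cite{Thommesen}.

Let $\Omega_i$ be the set of orbits in $\Z_{b_i}\setminus\{0\}$, and put
$\nu_i=|\Omega_i|=(b_i-1)/m_i>t^4$. For an interval $I\subseteq[1:t]$,
write
\[
G_I=\prod_{i\in I}U_{b_i}
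\qquad\text{and}\qquad
\Omega_I=\prod_{i\in I}\Omega_i ;
\]
both are singletons when $I$ is empty. An element of $\Omega_I$ is
called a \emph{cell} and is regarded as a product set of exponent
vectors. A \emph{word} on~$G_I$ is an $\Fbar$-linear combination of
monomials $\prod_{i\in I}x_i^{e_i}$ in which all the $e_i\in\Z_{b_i}$
are nonzero. A cell is \emph{active} in a word if one of its exponent
vectors has a nonzero coefficient.

\subsection{Words with few active cells}

The following uncertainty inequality is proved one factor at a time, in
the manner of~\cite{Meshulam}.

\begin{lemma}
\label{lem:few}
Let $j\in[0:t]$. A nonzero word on $G_{[1:j]}$ with at most $s$ active
cells has relative weight at least $1/(2s^2)$.
\end{lemma}

\begin{proof}
Consider first a nonzero word on $U_{b_i}$ with at most $h$ active
cells. By Lemma~\ref{lem:primes}(b), its relative weight is at least
\begin{equation}
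\label{eq:onelevel}
\max\Bigl\{1-\frac{hm_i}{b_i},\ \frac1{b_i}\Bigr\}
\ge\Bigl(1-\frac{m_i}{b_i}\Bigr)\frac1{h^2} .
\end{equation}
Indeed, the inequality is clear for $h=1$. For $2\le h\le b_i/(2m_i)$
the first term is at least $1/2$, and for larger~$h$ we have
$h^2\ge b_i$, since $b_i\ge4m_i^2$.

We show by induction on~$j$ that the relative weight in the lemma is at
least $s^{-2}\prod_{i\le j}(1-m_i/b_i)$. This suffices, since
$\sum_im_i/b_i\le t^{-3}\le1/2$. The case $j=0$ is trivial. For $j\ge1$,
write the word as
\[
f(x,x_j)=\sum_e x^e g_e(x_j) ,\qquad x\in G_{[1:j-1]} .
\]
Suppose that its active cells have $s'$ distinct projections to
$\Omega_{[1:j-1]}$. One of these projections extends to at most $s/s'$
active cells. Hence some nonzero $g_e$ has at most $s/s'$ active cells,
and by~(\ref{eq:onelevel}) its relative weight is at least
$(1-m_j/b_j)(s'/s)^2$. Whenever $g_e(x_j)\ne0$, the word $f(\cdot,x_j)$
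is nonzero and has at most $s'$ active cells. Applying the induction
hypothesis to these words completes the proof.
\end{proof}

\subsection{Words with a prescribed support}

Say that a set $Z\subseteq\Omega_I$ \emph{detects} a set
$T\subseteq G_I$ if every nonzero word supported on~$T$ has an active
cell in~$Z$. The next lemma is a randomized form of the successive
decoding of generalized concatenated codes~\cite{BZ}.

\begin{lemma}
\label{lem:cover}
For every $T\subseteq G_I$ there is a random set
$\calJ\subseteq\Omega_I$ which always detects~$T$ and which satisfies,
for every cell~$o$,
\[
\Prob\{o\in\calJ\}\le\frac{|T|}{|G_I|}+\sum_{i\in I}\frac1{\nu_i} .
\]
\end{lemma}

\begin{proof}
We use induction on~$|I|$. When $I$ is empty, take $\calJ=\Omega_I$ if
$T\ne\emptyset$ and $\calJ=\emptyset$ otherwise. In general, let $i$ be
the least element of~$I$, put $I'=I\setminus\{i\}$, and abbreviate
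$b_i,m_i,\nu_i$ to $b,m,\nu$. For $x'\in G_{I'}$, let $w(x')$ be the
number of~$x_i$ with $(x_i,x')\in T$, and define
\[
T_h=\{x'\in G_{I'}:w(x')\ge hm+2\} ,\qquad h\in[0:\nu-1] .
\]
Let $\calJ_h\subseteq\Omega_{I'}$ be the random set that the induction
hypothesis provides for~$T_h$. Independently of these sets, list
$\Omega_i$ in a uniformly random order $o_0,\ldots,o_{\nu-1}$. Put
\[
\calJ=\bigcup_{h=0}^{\nu-1}\{o_h\}\times\calJ_h .
\]

Let $f=\sum_e x_i^e g_e(x')$ be a nonzero word supported on~$T$, and let
$h$ be the least index such that $g_e\ne0$ for some $e\in o_h$. Each
function $f(\cdot,x')$ is a combination of $b-1-hm$ monomials. By
Lemma~\ref{lem:primes}(b), it is either zero or has at least $hm+2$
nonzero values. Hence $g_e$ is supported on~$T_h$, and therefore has an
active cell $o'\in\calJ_h$. The cell $(o_h,o')\in\calJ$ is then active
in~$f$. This shows that $\calJ$ detects~$T$.

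A given cell belongs to~$\calJ$ with probability at most
\[
\frac1\nu\sum_{h=0}^{\nu-1}\frac{|T_h|}{|G_{I'}|}
+\sum_{i'\in I'}\frac1{\nu_{i'}} .
\]
A point $x'$ with $w(x')<2$ lies in no~$T_h$. If $w(x')\ge2$, the
fraction of indices~$h$ for which $x'\in T_h$ is at most
\[
\frac{w(x')-2}{m\nu}+\frac1\nu
=\frac{w(x')-2}{b-1}+\frac1\nu
\le\frac{w(x')}{b}+\frac1\nu .
\]
Averaging over~$x'$ gives the stated bound.
\end{proof}

Call $T\subseteq G_I$ \emph{sparse} if $|T|\le t^{-2}|G_I|$. The
distribution in Lemma~\ref{lem:cover} depends on~$T$. We now pass to one
that does not, by a sampling argument of the kind used for matroids
in~\cite{Karger}.

\begin{lemma}
\label{lem:sampling}
Let $I$ be nonempty and let $T\subseteq G_I$ be sparse. Let $Z$ consist
of $\lceil z|\Omega_I|\rceil$ cells drawn independently and uniformly,
where $z>0$. Then
\[
\Prob\{Z\text{ does not detect }T\}\le|G_I|\cdot e^{-zt^2/2} .
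\]
\end{lemma}

\begin{proof}
Let $W$ be any linear space of words supported on~$T$. For a cell~$o$,
let $d_o$ be the rank of the linear map that sends a word in~$W$ to its
coefficients in~$o$. The set $\calJ$ of Lemma~\ref{lem:cover}
detects~$T$, so $\dim W\le\sum_{o\in\calJ}d_o$. Taking expectations and
using $\sum_i1/\nu_i\le t^{-2}$, we get
\[
\dim W\le\frac2{t^2}\sum_{o\in\Omega_I}d_o .
\]
Requiring that $o$ be inactive lowers the dimension of~$W$ by
exactly~$d_o$. For a uniformly random~$o$, the expected dimension that
remains is thus at most $(1-t^2/(2|\Omega_I|))\dim W$.

Start from the space of all words supported on~$T$, and impose the cells
of~$Z$ one at a time. The expected dimension at the end is at most
$|G_I|e^{-zt^2/2}$. The set $Z$ fails to detect~$T$ only if this
dimension is at least~$1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:beyond}}

Put $\eta=(1-R)/3$. For $j\in[1:r]$, let $I_j=[(j-1)r+1:jr]$ be the
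$j$th block, and call the elements of $\Omega_{[1:(j-1)r]}$ its
\emph{prefixes}. Since $b_i\le t^{32}$, we have
\[
|G_{I_j}|\le B:=t^{32r}
\qquad\text{and}\qquad
A\le t^{32t} .
\]

\begin{lemma}
\label{lem:design}
For large~$r$ one can assign, to every $j\in[1:r]$ and every prefix~$p$
of the $j$th block, a set $Z_p\subseteq\Omega_{I_j}$ with
$|Z_p|\le(\eta/r)|\Omega_{I_j}|$, in such a way that the following
holds. For every~$j$ and every sparse $T\subseteq G_{I_j}$, there are
fewer than $B$ prefixes~$p$ for which $Z_p$ does not detect~$T$.
\end{lemma}

\begin{proof}
Draw the sets $Z_p$ independently as in Lemma~\ref{lem:sampling}, with
$z=\eta/(2r)$. The bound on $|Z_p|$ holds because
$z|\Omega_{I_j}|\ge1$. For given~$j$, $T$, and~$p$, the probability that
$Z_p$ does not detect~$T$ is at most
\[
A\cdot\exp\bigl(-\eta t^{3/2}/4\bigr)\le\frac1{4rA} ,
\]
since $\log A=O(t\log t)$. There are at most $A$ prefixes, so the
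probability that this happens for $B$ or more of them is at most
$A^B(4rA)^{-B}=(4r)^{-B}$. The number of pairs $(j,T)$ is at most
$r2^B$, and $r2^B(4r)^{-B}<1$.
\end{proof}

Fix such an assignment. Define $\calS_j\subseteq\Omega_{[1:jr]}$ by
$\calS_0=\Omega_\emptyset$ and
\[
\calS_j=\bigl\{(p,o):p\in\calS_{j-1},\
o\in\Omega_{I_j}\setminus Z_p\bigr\} .
\]

\begin{lemma}
\label{lem:weight}
Let $j\in[0:r]$. A nonzero word on $G_{[1:jr]}$ whose active cells all
lie in~$\calS_j$ has relative weight at least $t^{-2j}/(2B^3)$.
\end{lemma}

\begin{proof}
We use induction on~$j$, the case $j=0$ being trivial. Write the word as
\[
f(x,y)=\sum_e x^e g_e(y) ,
\qquad x\in G_{[1:(j-1)r]} ,\quad y\in G_{I_j} ,
\]
and let $T=\{y:f(\cdot,y)\ne0\}$. Let $P\subseteq\calS_{j-1}$ be the set
of prefixes of the active cells of~$f$. For $y\in T$, the word
$f(\cdot,y)$ is nonzero and its active cells lie in~$P$.

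\emph{Case 1: $|P|<B$.}
The set $T$ is nonempty, so its density is at least $1/B$. By
Lemma~\ref{lem:few}, each $f(\cdot,y)$ with $y\in T$ has relative weight
at least $1/(2B^2)$. Hence $f$ has relative weight at least $1/(2B^3)$.

\emph{Case 2: $|P|\ge B$.}
Each $p\in P$ contains an exponent vector~$e$ with $g_e\ne0$. The word
$g_e$ is supported on~$T$ and has no active cell in~$Z_p$, so $Z_p$ does
not detect~$T$. By Lemma~\ref{lem:design}, the density of~$T$ exceeds
$t^{-2}$. The claim follows by applying the induction hypothesis to
$f(\cdot,y)$ for each $y\in T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beyond}]
Let $S\subseteq\Z_A$ be the union of the cells in~$\calS_r$. This set is
closed, and its orbits all have size~$K$. For large~$r$,
\[
\frac{|S|}{A}\ge\Bigl(1-\frac\eta r\Bigr)^r
\prod_{i=1}^t\Bigl(1-\frac1{b_i}\Bigr)\ge1-2\eta ,
\]
and Lemma~\ref{lem:weight} gives $\delta_A(S)\ge t^{-98r}/2$. By
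Lemma~\ref{lem:lifting}(a), there is a cyclic code of length $n=q^K-1$
with rate at least $1-3\eta=R$ and relative distance at least
\[
\frac\eta2\cdot t^{-98r}=\exp\bigl(-O(\sqrt t\,\log t)\bigr) .
\]
We have $t^{2t}<K\le(2t^2)^t$ and $\log q=O(t^{32})$. Consequently
$\log\log n=\Theta(t\log t)$ and $\log\log\log n=\Theta(\log t)$. This
yields the stated relative distance, as well as
$\log q\le(\log\log n)^{32}$ for large~$r$.
\end{proof}

\begin{remark}
Property~(b) of Lemma~\ref{lem:primes} is established only for primes
$b_i=O(\log q)$, and a fixed field has only finitely many of those.
This is what prevents the argument from settling
Problem~\ref{prob:cyclic}, or from proving Theorem~\ref{thm:beyond},
over a fixed field.
\end{remark}

\section{Shortened cyclic codes}
\label{sec:shortened}

In a cyclic concatenation, the inner code also determines the field of
the outer code. Shortening allows these two to be chosen separately:
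below, $h(x)$ provides the inner distance, while an unrelated
element~$\beta$ provides the field.

\begin{proof}[Proof of Theorem~\ref{thm:shortened}]
Put $\eta=(1-R)/3$, and fix an odd prime~$\ell$ that does not
divide~$q$. Let $j$ be large and let $m$ be the order of~$q$
modulo~$\ell^j$. Then $m=\Theta(\ell^j)$, since for all large~$j$ this
order is multiplied by~$\ell$ whenever $j$ increases by~$1$. Define
\[
M=(q^m-1)/\ell^j
\qquad\text{and}\qquad
n=mM .
\]
Let $\xi$ be a primitive element of $\GF(q^m)$. Then
$\zeta=\xi^{\ell^j}$ has order~$M$, while $\beta=\xi^M$ has
order~$\ell^j$ and hence degree~$m$ over~$\F$.

We first choose the inner polynomial, by averaging as
in~\cite{Kasami,Piret}. Let $e$ be the least integer with
$q^e\ge16m^2$; for large~$m$ we have $e\ge2$. The number of monic
irreducible polynomials of degree~$e$ is at least
$(q^e-2q^{e/2})/e\ge q^e/(2e)$. Let $h(x)$ be the product of a uniformly
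random set of $\kappa=\lceil\eta m/e\rceil$ of them. A nonzero
polynomial of degree less than~$m$ has fewer than $m/e$ irreducible
factors of degree~$e$, so it is divisible by $h(x)$ with probability at
most
\[
(2m/q^e)^\kappa\le q^{-e\kappa/2}\le q^{-\eta m/2} .
\]
Choose $\gamma=\gamma(q,\eta)>0$ so that, for large~$m$, fewer than
$q^{\eta m/2}$ polynomials of degree less than~$m$ have weight below
$\gamma m$. Then for some choice of $h(x)$, every nonzero multiple of
$h(x)$ of degree less than~$m$ has weight at least $\gamma m$. Such an
$h(x)$, as well as the field $\GF(q^m)$ and the element~$\xi$, can be
found by exhaustive search in time $q^{O(m)}=n^{O(1)}$.

Let $g(x)$ be the least common multiple of $h(x^M)$ and the minimal
polynomials of $\xi\zeta^k$ over~$\F$, for
$0\le k<\lceil\eta M\rceil$. For large~$m$,
\[
\deg g\le M(\eta m+e)+m(\eta M+1)\le3\eta n=(1-R)n .
\]
Since $h(x)$ divides $x^{q^e-1}-1$, the polynomial $g(x)$ divides
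$x^N-1$, where
\[
N=(q^m-1)(q^e-1)=n\cdot\frac{\ell^j(q^e-1)}{m}=\Theta(n\log^2n) .
\]

It remains to bound the distance. Write a nonzero multiple of $g(x)$ of
degree less than~$n$ as
\[
f(x)=\sum_{i=0}^{M-1}x^if_i(x^M) ,\qquad\deg f_i<m .
\]
As $h(x^M)$ divides $f(x)$, each $f_i(x)$ is divisible by $h(x)$, so
each nonzero $f_i(x)$ has weight at least $\gamma m$. Put
$c_i=\xi^if_i(\beta)$. Because $\beta$ has degree~$m$, we have $c_i=0$
exactly when $f_i=0$. Furthermore,
\[
\sum_{i=0}^{M-1}c_i\zeta^{ik}=f(\xi\zeta^k)=0 ,
\qquad 0\le k<\lceil\eta M\rceil .
\]
By the nonsingularity of Vandermonde matrices, more than $\eta M$ of the
$c_i$ are nonzero. The weight of $f(x)$ is therefore at least
$\eta\gamma n$, and we may take $\delta=\eta\gamma$.
\end{proof}

\end{document}
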